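# Universal decay and stationary solutions for the undamped isentropic Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the isentropic Euler equations on the circle, for any γ > 1, with or without a white-in-time force. We prove that every finite-energy entropy solution dissipates energy at least at the Kolmogorov rate $\mathcal E^{3/2}$, in a time-integrated sense. The constant depends only on γ, and large data and vacuum are allowed. Without forcing, this gives the sharp bound $\mathcal E(t)\le C_\gamma t^{-2}$, independent of the initial data. With homogeneous random forcing, it gives statistically stationary solutions in the centre-of-mass frame, with no damping or viscosity. This answers the existence question of Berthelin and Vovelle. We also show that the change of frame is necessary.

## 1. Introduction

On $\mathbb T=\mathbb R/\mathbb Z$ consider
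$$
d\rho+\partial_x m\,dt=0,\qquad dm+\partial_x(\rho u^2+p)\,dt=\rho\sum_j a_j\,d\beta_j. \tag{1.1}
$$
Here $m=\rho u$, $p=\kappa\rho^\gamma$, $\theta=(\gamma-1)/2$ and $\kappa=\theta^2/\gamma$. The $\beta_j$ are independent Brownian motions for a filtration satisfying the usual conditions. The coefficients $a_j(t,x,\omega)$ are progressively measurable and may depend on the solution. We write $|a|^2=\sum_j a_j^2$.

### 1.1 Previous results

Berthelin and Vovelle [BV] constructed martingale entropy solutions of (1.1); see also [CHW]. They asked whether shocks alone can balance the energy supplied by the noise and produce a statistical equilibrium, and they gave numerical evidence for this.

Such equilibria are known for scalar laws [EKMS, DV] and for viscous compressible fluids [BFHM]. Kuan, Tawri and Trivisa [KTT] constructed stationary solutions of (1.1) after adding linear damping, and left the undamped problem open. See also [DKT] for the damped system.

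The obstacle is already present without noise. Glimm and Lax [GL] constructed periodic solutions of small oscillation whose amplitude decays like $1/t$. Chen and Frid [CF] proved that bounded periodic entropy solutions of any size converge to their mean, without a rate. On the line there are decay estimates of Tsuge [Ts] for solutions of a difference scheme, and of Talamini [Ta] for bounded vanishing-viscosity solutions away from vacuum. To our knowledge, no decay rate was known for general large periodic solutions.

### 1.2 Entropy solutions

Write $U=(\rho,m)$, $c=\rho^\theta$ and $M=|u|+c$, with $u=m=0$ at vacuum. A bar denotes the integral over $\mathbb T$. Let $\varpi$ be the probability measure on $(-1,1)$ proportional to $(1-s^2)^\lambda ds$, where $\lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$. The weak entropy pairs of [LPT] are
$$
\eta_g=\rho\int g(u+cs)\,d\varpi(s),\qquad q_g=\rho\int (u+\theta cs)\,g(u+cs)\,d\varpi(s).
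$$
Let $\mathcal G$ be the space of smooth $g$ such that $g''$ has compact support.

An **entropy solution** on $(0,T)$ is a progressively measurable $U$ with $\rho\ge0$ and $\bar\rho=1$ that satisfies two conditions. First, for all $T'<T$,
$$
\mathbb E\operatorname*{ess\,sup}_{t<T'}\overline{\rho M^2}+\mathbb E\int_0^{T'}\overline{\rho|a|^2}\,dt<\infty .
$$
Second, for every convex $g\in\mathcal G$, almost surely in the sense of distributions,
$$
d\eta_g+\partial_xq_g\,dt\le \tfrac12|a|^2\eta_{g''}\,dt+\sum_j a_j\eta_{g'}\,d\beta_j. \tag{1.2}
$$

Affine $g$ give (1.1). The class contains the periodic solutions of [LPT, LPS] and the martingale solutions constructed in [BV]. (The factor $\frac12$ is missing from the displayed definition in the arXiv text of [BV], but is present in the entropy balance from which their solutions are obtained.)

Let $P=\bar m$ be the total momentum. The energy and the input rate in the centre-of-mass frame are
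$$
\mathcal E=\int_{\mathbb T}\Big(\tfrac12\rho(u-P)^2+\frac{\kappa(\rho^\gamma-1)}{\gamma-1}\Big)dx\ge0,
\qquad I=\tfrac12\sum_j\int_{\mathbb T}\rho\,(a_j-\overline{\rho a_j})^2dx .
$$
We use the right-continuous version of $\mathcal E$. We write $D(s,t]$ for the energy dissipated during $(s,t]$; it is defined in §2.2. The **centred version** of $U$ has density and velocity
$$
(\rho,\ u-P)\Big(t,\ x+\int_0^tP\Big).
$$

### 1.3 New results

**Theorem 1.** There is a constant $C_\gamma$ such that every entropy solution satisfies
$$
\mathbb E\int_s^t\mathcal E^{3/2}\,dr\le C_\gamma\Big(\mathbb E\,\mathcal E(s)+\mathbb E\int_s^tI\,dr\Big),\qquad 0\le s<t<T .
$$

**Theorem 2.** If $\mathbb E I(t)\le\iota$ for almost every $t$, then
$$
\mathbb E\,\mathcal E(t)\le C_\gamma\big(t^{-2}+\iota^{2/3}\big).
$$
In particular, every unforced entropy solution satisfies $\mathcal E(t)\le C_\gamma t^{-2}$. This is sharp: for each $t>0$, some unforced solution has $\mathcal E(t)\ge c_\gamma t^{-2}$, where $c_\gamma>0$.

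By scaling, on a circle of length $L$ the unforced bound on the energy per unit mass is $C_\gamma L^2/t^2$, whatever the mean density and the sound speed.

Now take the homogeneous noise considered in [BV]:
$$
\sum_j a_j\,d\beta_j=\sum_{k\ge1}\sigma_k\big(\cos(2\pi kx)\,d\beta_k^\flat+\sin(2\pi kx)\,d\beta_k^\sharp\big),\qquad 0<A^2:=\sum_k\sigma_k^2<\infty. \tag{1.3}
$$
A process is *stationary* if its law on $L^1_{\rm loc}([0,\infty)\times\mathbb T)$ is invariant under time shifts.

**Theorem 3.** Assume (1.3).

1. On some stochastic basis there is an entropy solution on $(0,\infty)$ whose centred version is stationary.
2. For every such solution, the mean dissipation rate $\varepsilon=\mathbb E D(t,t+1]$ satisfies
$$
0<\varepsilon=\mathbb E I\le A^2/2,\qquad \mathbb E\,\mathcal E^{3/2}\le C_\gamma\,\varepsilon .
$$
3. If $A\le A_1$, then also $\varepsilon\ge c_1A^2$ and $\mathbb E\,\mathcal E^{3/2}\ge c_1\sup_k\sigma_k^2/k$, where $c_1=c_1(\gamma,A_1)>0$.
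4. No entropy solution is itself stationary.

For a noise of fixed shape and bounded amplitude, we thus obtain the two-sided Kolmogorov law $\varepsilon\asymp\mathbb E\,\mathcal E^{3/2}$.

Uniqueness of entropy solutions is not known, so stationary solutions take the place of invariant measures, as in [BFHM, KTT]. We do not prove uniqueness of the stationary law. The constant $C_\gamma$ comes from a compactness argument and is not explicit.

To prove Theorem 1 we show that a flow of energy $E$ cannot be almost conservative for a time much longer than $E^{-1/2}$. When $E$ is of order one, we combine a new tail estimate with compensated compactness, in the spirit of [CF]. The hypersonic limit $E\to\infty$ and the acoustic limit $E\to0$ each need a different rigidity argument.

## 2. Preliminaries

Implicit constants depend only on γ and on fixed test functions.

### 2.1 Functions of the state

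Let $\pi_U$ be the law of $u+cs$ under $\varpi$. Then
$$
\begin{aligned}
B_{g,h}:=\eta_gq_h-\eta_hq_g&=\theta\rho^2\iint g(v)h(v')(v'-v)\,d\pi_Ud\pi_U\\
&=\tfrac\theta2\rho^2\iint\big(g(v)h(v')-g(v')h(v)\big)(v'-v)\,d\pi_Ud\pi_U .
\end{aligned}\tag{2.1}
$$
Note that $\rho^2c^2=\rho^{\gamma+1}$, that $\int s^2d\varpi=\theta/\gamma$, and that $B_{1,v}=\kappa\rho^{\gamma+1}$.

For $g\in C_c^\infty$,
$$
|\eta_g|+|q_g|\lesssim\rho(1+c)^{1/2}. \tag{2.2}
$$
Indeed, $\pi_U(\operatorname{supp}g)\lesssim(1+c)^{-1/2}$ because $\lambda>-\frac12$, and $|u|\lesssim1+c$ whenever this mass is nonzero.

Let $U_\circ=(1,0)$ be the rest state, and put
$$
\mathsf d=\min(1,|u|+|c-1|),\qquad e=\tfrac12\rho u^2+\tfrac{\kappa}{\gamma-1}\big(\rho^\gamma-1-\gamma(\rho-1)\big).
$$
Then
$$
e\asymp \mathsf d^2+\rho M^2\,1_{M\ge4}, \tag{2.3}
$$
and $\mathcal E=\bar e$ when $P=0$.

We use the following result of Chen and Perepelitsa [CP, §§5–7], which extends [LPT, LPS, LW].

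**Reduction theorem.** *Let ν be a probability measure on the states, with the vacuum regarded as one point. Suppose that $\int(\rho^{\gamma+1}+\rho|u|^3)\,d\nu<\infty$ and that*
$$
\nu(B_{g,h})=\nu(\eta_g)\nu(q_h)-\nu(\eta_h)\nu(q_g)\qquad\text{for all }g,h\in C_c^\infty. \tag{2.4}
$$
*Then ν is a Dirac mass, possibly at the vacuum.*

Fix a countable set $\mathcal G_*\subset C_c^\infty$ such that, for each bounded open interval $J$ with rational endpoints, its members supported in $J$ are uniformly dense in $C_c(J)$. It suffices to check (2.4) on $\mathcal G_*$. We also put into $\mathcal G_*$ the function $h$ of Lemma 5.1 and its reflection; these depend only on γ.

### 2.2 Dissipation

For $g\in\mathcal G$ define $\mu_g$ by
$$
d\eta_g+\partial_xq_g\,dt=\tfrac12|a|^2\eta_{g''}\,dt+\sum_ja_j\eta_{g'}\,d\beta_j-\mu_g. \tag{2.5}
$$
It is linear in $g$, and it is a nonnegative measure when $g$ is convex.

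Fix an even cutoff $\chi\in C_c^\infty$, nonincreasing in $|v|$ and equal to 1 on $[-1,1]$. Let $g_R''=\chi(\cdot/R)$ with $g_R(0)=g_R'(0)=0$. As $R\to\infty$, the measures $\mu_{g_R}$ increase to a measure $D$. Since $\|g''\|_\infty g_R\pm g$ is convex for large $R$,
$$
|\mu_g|\le\|g''\|_\infty D\qquad(g\in\mathcal G). \tag{2.6}
$$

Integrate (2.5) for $g_R$ over $\mathbb T$, let $R\to\infty$, and subtract Itô's formula for $P^2/2$. This shows that $D$ is finite on $(0,T']\times\mathbb T$ for $T'<T$, and that
$$
\mathcal E(t)+D(s,t]=\mathcal E(s)+\int_s^tI\,dr+\mathcal M_t-\mathcal M_s,\qquad d[\mathcal M]\le4\mathcal EI\,dt, \tag{2.7}
$$
where $\mathcal M$ is a continuous martingale. Thus $\mathcal E$ has a càdlàg version on $[0,T)$, and each $\eta_g$ has a version that is a càdlàg $H^{-2}$-valued semimartingale.

Put $\Gamma(s,t]=D(s,t]+\int_s^tI$. The Burkholder–Davis–Gundy (BDG) inequality gives
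$$
\mathbb E\sup_{[s,t]}\mathcal E+\mathbb E\,\Gamma(s,t]\lesssim\mathbb E\,\mathcal E(s)+\mathbb E\int_s^tI. \tag{2.8}
$$

### 2.3 Two stochastic lemmas

**Lemma 2.1.** Let $b=b(0)+\sum_j\int b_j\,d\beta_j$ be a real square-integrable martingale, and let $X=\int_0^tb$. If $U$ is an entropy solution, then $(\rho,u-b)(t,x+X)$ is an entropy solution with coefficients $a_j(t,x+X)-b_j$.

*Proof.* We follow the usual proof of the Itô–Wentzell formula [Kr]. Fix a convex $g\in\mathcal G$ and a smooth $\varphi\ge0$. For fixed $y,z$, apply (1.2) to $\int\eta_{g(\cdot-z)}\varphi(x-y)\,dx$. Multiply by $\phi_\delta(y-X)\phi_\delta(z-b)$, where $\phi_\delta\ge0$ is a mollifier. Apply Itô's product rule, integrate in $(y,z)$ by stochastic Fubini, and integrate by parts.

The coefficient of $\eta_{g'}d\beta_j$ becomes $a_j-b_j$. The coefficient of $\eta_{g''}dt$ becomes $\sum_j(\frac12a_j^2-a_jb_j+\frac12b_j^2)$. The derivative of $X$ cancels the last term in
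$$
q_{g(\cdot-b)}(\rho,u)=q_g(\rho,u-b)+b\,\eta_g(\rho,u-b).
$$
We obtain the required inequality with $g$ and $\varphi$ mollified. Let $\delta\to0$. ∎

Taking $b=P$, we may assume in Theorems 1 and 2 that $P\equiv0$. We call such solutions *centred*. They satisfy $I=\frac12\overline{\rho|a|^2}$.

**Lemma 2.2.** Work on $\mathbb T_\ell=\mathbb R/\ell\mathbb Z$ with $\ell\ge1$. Let ζ be a bounded stopping time such that $\|\rho\|_{L^\gamma}\le C_0$ before ζ. Let $g\in\mathcal G$ and $\frac{\gamma+1}{2\gamma}<s\le1$. Then $\mathcal N=\sum_j1_{(0,\zeta)}a_j\eta_{g'}\dot\beta_j$ satisfies
$$
\mathbb E\|\mathcal N\|^2_{H^{-s}(\mathbb R\times\mathbb T_\ell)}\lesssim_s C_0\,\mathbb E\int_0^\zeta\!\!\int\rho|a|^2,
$$
uniformly in $\ell$.

*Proof.* Apply Itô's isometry to the space-time Fourier transform and integrate in the time frequency. The left side becomes
$$
C_s\,\mathbb E\sum_j\int_0^\zeta\|a_j\eta_{g'}\|^2_{H^{1/2-s}}\,dt.
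$$
For $r=2\gamma/(\gamma+1)$ we have $L^r\subset H^{1/2-s}$, and $\|\rho a_j\|_{r}^2\le\|\rho\|_\gamma\int\rho a_j^2$. ∎

## 3. Interaction and tail estimates

A **window** consists of a centred solution, numbers $E>0$ and $\tau\in[E^{-1/2},T)$, and a stopping time $\zeta\le\tau$, such that
$$
\mathcal E\le4E\ \text{ on }[0,\zeta),\qquad\mathbb E\,\Gamma(0,\zeta]\le E .
$$
For a window we write
$$
\langle F\rangle=\frac1\tau\,\mathbb E\int_0^\zeta\!\!\int_{\mathbb T}F\,dx\,dt .
$$
Let $N_g$ and $L_g$ denote any deterministic bounds, valid before ζ, of the form
$$
\|\eta_g-k_g\|_{L^1}\le N_g,\qquad\overline{\eta_{g'}^2/\rho}\le L_g^2,
$$
where $k_g$ is a constant of our choice.

The next lemma is a periodic, stochastic form of the interaction identity used in [GP].

**Lemma 3.1.** If $g,h\in\mathcal G$ and $g$ is bounded, then
$$
\big|\langle B_{g,h}\rangle-\langle\bar\eta_g\bar q_h-\bar\eta_h\bar q_g\rangle\big|
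\le\frac{N_gN_h+E\big(N_g\|h''\|_\infty+N_h\|g''\|_\infty+L_gL_h\big)}{\tau}. \tag{3.1}
$$
The left side is unchanged if constants are subtracted from $\eta_g,q_g,\eta_h,q_h$.

*Proof.* Let $S$ be the odd periodic function with $S'=\delta_0-1$, so that $|S|\le\frac12$. Let a superscript δ denote mollification in $x$, and put
$$
J=\iint S(x-y)\,\eta_g^\delta(x)\,\eta_h^\delta(y)\,dx\,dy.
$$
Since $S$ has mean zero, $|J|\le\frac12N_gN_h$ before ζ.

Apply Itô's product rule on $[0,\zeta)$, using (2.5). The flux terms give the drift
$$
-\overline{\eta_g^\delta q_h^\delta-\eta_h^\delta q_g^\delta}+\bar\eta_g\bar q_h-\bar\eta_h\bar q_g .
$$
By (2.6), the dissipation terms, including jumps, and the terms containing $\eta_{g''}$ or $\eta_{h''}$ contribute at most
$$
\tfrac12\big(N_g\|h''\|_\infty+N_h\|g''\|_\infty\big)\Gamma(0,\zeta].
$$
The cross variation is at most $L_gL_h\int_0^\zeta I$, by Cauchy–Schwarz. The martingale term has mean zero. This proves (3.1) with the four factors in $B_{g,h}$ mollified.

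For $(g,h)=(1,v)$ the mollified expression is at least $\rho^\delta p^\delta$, because $(m^\delta)^2\le\rho^\delta(\rho u^2)^\delta$. Fatou's lemma gives $\langle\rho^{\gamma+1}\rangle<\infty$. For compactly supported $g,h$, all four factors are therefore square integrable by (2.2), and we may let $\delta\to0$.

In general, replace $g,h$ by $g^R=g\chi(\cdot/R)$ and $h^R=h\chi(\cdot/R)$. The bounds on the right of (3.1) change by $O(1/R)$. Uniformly in $R\ge1$,
$$
|g^R|+|(h^R)'|\lesssim1,\qquad |h^R|\lesssim1+|v|,\qquad|(g^R)'|\lesssim(1+|v|)^{-1}.
$$
Hence $|g^R(v)h^R(v')-g^R(v')h^R(v)|\lesssim|v-v'|$. By (2.1), $|B_{g^R,h^R}|\lesssim\rho^{\gamma+1}$. Dominated convergence completes the proof. ∎

The choice $(g,h)=(1,v)$ gives
$$
\big|\kappa\langle\rho^{\gamma+1}\rangle-\langle\rho u^2+p\rangle\big|\lesssim\sqrt E/\tau,\qquad\text{and so}\qquad\langle\rho^{\gamma+1}\rangle\lesssim1+E. \tag{3.2}
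$$

**Lemma 3.2.** There is $K_0=K_0(\gamma)\ge32$ such that, in every window,
$$
\langle\rho^{\gamma+1}1_{M\ge K}\rangle\lesssim E^2/K^2\qquad\text{for }K\ge32\sqrt{1+E}, \tag{3.3}
$$
$$
\langle\rho M^3\,1_{M\ge K_0\sqrt{1+E}}\rangle\lesssim E^{3/2}. \tag{3.4}
$$

*Proof.* Take a smooth $0\le\psi\le1$ that vanishes on $(-\infty,\frac18]$ and equals 1 on $[\frac14,\infty)$. Put $g=\psi(\cdot/K)$ and $h=vg$. By (2.1),
$$
B_{g,h}=\tfrac\theta2\rho^2\iint g(v)g(v')(v-v')^2d\pi_Ud\pi_U\gtrsim\rho^{\gamma+1}1_{u\ge0,\ M\ge K},
$$
because $g(u+cs)=1$ when $u\ge0$, $M\ge K$ and $s\ge\frac12$.

These entropy pairs vanish unless $M\ge K/8\ge4$. By (2.3), the product terms in (3.1) are $O(E^2/K^2)$, and we may take
$$
N_g\lesssim E/K^2,\quad N_h\lesssim E/K,\quad L_g\lesssim\sqrt E/K^2,\quad L_h\lesssim\sqrt E/K.
$$
Also $\|g''\|_\infty\lesssim K^{-2}$ and $\|h''\|_\infty\lesssim K^{-1}$. The right side of (3.1) is therefore $O(E^2/(K^3\tau))=O(E^2/K^2)$. The case $u\le0$ is symmetric. This proves (3.3).

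Now let $K=32\sqrt{1+E}$. Choose a smooth odd $h$ that vanishes on $[-K,K]$, with $0\le h''\le1$ on $(0,\infty)$ and $h''=1$ on $[2K,\infty)$. Define $h_R\in\mathcal G$ by $h_R''=h''\chi(\cdot/R)$ and $h_R(0)=h_R'(0)=0$. By (2.1) and a dyadic sum of (3.3),
$$
\langle B_{1,h_R}\rangle\lesssim\langle\rho^{\gamma+1}M1_{M\ge K}\rangle\lesssim E^2/K\le E^{3/2}.
$$
We have $\bar m=0$, $N_1=1$, $L_1=0$ and $N_{h_R}\lesssim E$. Thus (3.1) gives $\langle q_{h_R}\rangle\lesssim E^{3/2}$.

Since $h_R$ is odd and nondecreasing, both terms in
$$
q_{h_R}=u\,\eta_{h_R}+\theta\rho c\int s\,h_R(u+cs)\,d\varpi
$$
are nonnegative. Fatou's lemma gives $\langle q_h\rangle\lesssim E^{3/2}$.

As $M/K\to\infty$, $h(Mv)/M^2\to v|v|/2$ uniformly on $[-1,1]$. The same decomposition shows that $q_{v|v|}/\rho$ is positive on the compact set $|u|+c=1$, as observed in [LPT]. Hence $q_h\gtrsim\rho M^3$ once $M/K$ is large. This proves (3.4). ∎

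## 4. Proofs of Theorems 1 and 2

The following proposition is proved in §5.

**Proposition 4.1.** There is an integer $n=n(\gamma)\ge1$ with the following property. Let $E>0$, and let $U$ be a centred solution with $E\le\mathcal E(0)\le2E$ almost surely. Suppose that $\tau=nE^{-1/2}<T$, and put
$$
\zeta=\tau\wedge\inf\{t:\mathcal E(t)\notin(E/2,4E)\}.
$$
Then $\mathbb E\,\Gamma(0,\zeta]\ge E/n$.

*Proof of Theorem 1.* For $E\in2^{\mathbb Z}$ put $\Omega_{r,E}=\{E\le\mathcal E(r)<2E\}$. If $r+\tau\le t$, apply the proposition from time $r$, conditionally on this event. We get
$$
\frac En\,\mathbb P(\Omega_{r,E})\le\mathbb E\int_{(r,r+\tau]}1_{E/2\le\mathcal E(r'-)\le4E}\,d\Gamma(r').
$$
Integrate in $r$. The remaining values of $r$ form an interval of length at most τ, so
$$
E^{3/2}\int_s^t\mathbb P(\Omega_{r,E})\,dr\le n^2\,\mathbb E\int_{(s,t]}1_{E/2\le\mathcal E(r'-)\le4E}\,d\Gamma(r')+nE\,\mathbb P\big(\sup_{[s,t]}\mathcal E\ge E\big).
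$$
Sum over $E$ and use (2.8). ∎

*Proof of Theorem 2.* Let $y=\mathbb E\,\mathcal E$. By (2.7), Theorem 1 and Jensen's inequality,
$$
y(t)\le y(s)+\iota(t-s),\qquad\int_s^ty^{3/2}\le C\big(y(s)+\iota(t-s)\big).
$$
Set $L=16C$. Suppose that $y(s)\le B$ and $B^{3/2}\ge4L\iota$, and let $\delta=L/\sqrt B$. Then $\iota\delta\le B/4$. The second inequality gives $y(r)\le B/4$ for some $r\in(s,s+\delta)$. The first then gives $y(s+\delta)\le B/2$.

Given $t$, put
$$
B_i=2^i\max\{(4L\iota)^{2/3},(4L/t)^2\},\qquad t_0=t,\qquad t_i=t_{i-1}-L/\sqrt{B_i}.
$$
All the $t_i$ are positive. Since $y$ is bounded on $[0,t]$, we have $y(t_i)\le B_i$ for large $i$. Descending induction gives $y(t)\le B_0$, which is the upper bound.

For sharpness, and for later use, consider a centred solution and the Fourier coefficients $\hat\rho_k,\hat m_k$ with $k\ge1$. Put
$$
Y_k=|\hat m_k|^2+\theta^2|\hat\rho_k|^2\lesssim\mathcal E.
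$$
The momentum flux equals $\kappa+\theta^2(\rho-1)+O(e)$, and its linear part conserves $Y_k$. Therefore
$$
dY_k=O\big(k\,\mathcal E\sqrt{Y_k}\big)\,dt+\sum_j\big|\widehat{(\rho a_j)}_k\big|^2dt+d(\text{martingale}). \tag{4.1}
$$
Take an unforced solution with data $\rho_0=1$, $u_0=b\cos2\pi x$ and $\mathcal E\le b^2/4$; one exists by [LPS] or [BV]. Then $\sqrt{Y_1(t)}\ge b/2-C'b^2t$. The choice $b=1/(4C't)$ gives $\mathcal E(t)\gtrsim t^{-2}$. ∎

## 5. Proof of Proposition 4.1

Suppose the proposition fails for every $n$. We obtain a sequence of windows with
$$
\tau=nE^{-1/2},\qquad\mathbb E\,\Gamma(0,\zeta]<E/n.
$$
We usually suppress the index $n$, and we pass to subsequences freely.

By (2.7) and BDG, $\mathbb E\sup_{t\le\zeta}|\mathcal E(t)-\mathcal E(0)|\lesssim E/\sqrt n$. Hence $\mathbb P(\zeta<\tau)\to0$, and
$$
\langle1\rangle\to1,\qquad\langle e\rangle\ge\big(\tfrac12-o(1)\big)E. \tag{5.1}
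$$

Consider the first $n$ members $g$ of $\mathcal G_*$, together with their rescalings $g(\cdot/\sqrt E)$. Partition the probability space into countably many $\mathcal F_0$-events on which each corresponding $\bar\eta_g(0)$ is within $\min(1,E)/n$ of a constant $b_g$. On at least one of these events, the conditional mean of $\Gamma(0,\zeta]$ is less than $E/n$. Condition on that event. The preceding statements remain valid, and (2.5), (2.6) and BDG give
$$
\mathbb E\sup_{t<\zeta}|\bar\eta_g(t)-b_g|\lesssim\frac{\min(1,E)+\|g''\|_\infty E}{n}+L_g\sqrt{E/n}. \tag{5.2}
$$

There are three cases.

### 5.1 The case $E\to E_\infty\in(0,\infty)$

Let ν be a vague limit on $\{\rho>0\}$ of the measures $F\mapsto\langle F(U)\rangle$. Place its missing mass at the vacuum. By Lemma 3.2, $\langle F\rangle\to\nu(F)$ for every $F$ that is continuous on $\{\rho>0\}$ and satisfies $|F|\lesssim\rho(1+M^2)+\rho^{\gamma+1}$. The moments required by the reduction theorem are finite, by (3.2) and (3.4).

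For $g,h\in\mathcal G_*$, the right side of (3.1) tends to zero. By (5.2) and the boundedness of $\bar q_h$,
$$
\langle\bar\eta_g\bar q_h\rangle=\langle\eta_g\rangle\langle q_h\rangle+o(1).
$$
Thus (2.4) holds, and ν is a Dirac mass. Since $\nu(\rho)=1$ and $\nu(m)=0$, it is located at $U_\circ$. Hence $\langle e\rangle\to0$, contradicting (5.1).

### 5.2 The hypersonic case $E\to\infty$

Put $\ell=E^{1/(2\theta)}$. Let $\tilde U$ be the state with $\tilde\rho=\rho/\ell$ and $\tilde u=u/\sqrt E$, so that $\tilde c=c/\sqrt E$. Define measures on $\mathbb R$ and on the closed half-plane $\{\tilde c\ge0\}$ by
$$
f_n=\langle\rho\,\pi_{\tilde U}\rangle,\qquad\Lambda_n(F)=E^{-1}\langle\rho^{\gamma+1}F(\tilde u,\tilde c)\rangle=\langle\rho^2\tilde c^2F\rangle.
$$
By (3.2) and (3.3), the $\Lambda_n$ are bounded and tight. By (3.4), the $f_n$ have bounded third moments. Let Λ and $f$ be weak limits.

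The probability measure $f$ has mean zero. By (5.1), its second moment is at least 1, so it is not a Dirac mass. By (3.2) and Hölder's inequality,
$$
\langle\rho\tilde c^2\rangle=\langle\rho^\gamma\rangle/E\to0. \tag{5.3}
$$

**Step 1: Λ is concentrated at one state.** Take $g,h\in\mathcal G_*$ with disjoint supports. Apply (3.1) to $g(\cdot/\sqrt E)$ and $h(\cdot/\sqrt E)$, and divide by $\sqrt E$. For these functions $N\lesssim1$, $L\lesssim E^{-1/2}$, and the second derivatives are $O(1/E)$. The error is therefore $O(1/n)$.

By (5.2) and (5.3), the product terms converge to $\iint g(v)h(v')(v'-v)\,df\,df$. The double integral in (2.1) vanishes for small $\tilde c$, because the supports are disjoint. We may therefore pass to the limit in the remaining term too. With $\omega=\theta\tilde c^{-2}\Lambda|_{\{\tilde c>0\}}$, we obtain
$$
\int\pi_{\tilde U}\otimes\pi_{\tilde U}\,d\omega=f\otimes f\qquad\text{on }\{v\ne v'\}. \tag{5.4}
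$$

The left side gives no mass to any line. If $f$ had an atom $v_0$, the right side would give positive mass to $\{v_0\}\times(\mathbb R\setminus\{v_0\})$. So $f$ has no atoms, neither side charges the diagonal, and (5.4) holds on all of $\mathbb R^2$.

It follows that ω is a probability measure and that $\pi_{\tilde U}(g)$ has variance zero under ω for every $g$. Hence ω is a Dirac mass at a state $U_*$ with $\rho_*>0$, and $f=\pi_{U_*}$. In particular $u_*=0$.

Finally, (3.2) and (5.3) give
$$
\kappa\Lambda(1)=\int v^2df=\frac\theta\gamma c_*^2 .
$$
Thus $\Lambda(1)=c_*^2/\theta=\Lambda(\{U_*\})$, and
$$
\Lambda=\theta^{-1}c_*^2\,\delta_{U_*}. \tag{5.5}
$$

**Step 2: this is impossible.** Formula (5.5) says that, after rescaling, only $U_*$ and the vacuum occur. These states are incompatible in the sense of Ball and James [BJ]. We use a quantitative form of that fact.

Change variables to $x'=\ell x\in\mathbb T_\ell$ and $t'=\ell\sqrt E\,t$, and rescale the Brownian motions. Then $\tilde U$ satisfies (2.5) up to the rescaled stopping time $\zeta'$. It has mass 1 and $\|\tilde\rho\|_\gamma\lesssim1$, and its Γ is the original one divided by $E$. Moreover,
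$$
\mathbb E\int_0^{\zeta'}\!\!\int\tilde\rho^{\gamma+1}F(\tilde U)\,dx'dt'=n\Lambda_n(F). \tag{5.6}
$$

Choose $g_0,g_1\in C_c^\infty$ equal near $[-c_*,c_*]$ to $1/\rho_*$ and $v/p(\rho_*)$, respectively. Let $\mathsf A$ be the matrix with rows $1_{(0,\zeta')}(\eta_{g_i},q_{g_i})(\tilde U)$. Its value at $U_*$ is the identity. Put
$$
\Sigma=\{0<t'<\zeta',\ \tilde\rho>\rho_*/2\},\qquad R_1=\mathsf A1_{\Sigma^c},\qquad R_2=(\mathsf A-\mathrm{Id})1_\Sigma .
$$
By (2.2), $|R_1|\lesssim\tilde\rho1_{\tilde\rho\le\rho_*/2}$. Also $|R_2|^2/\tilde\rho^{\gamma+1}$ is bounded, and it tends to zero as $\tilde U\to U_*$. Hence (5.5) and (5.6) give
$$
\mathbb E\|R_1\|_{\gamma+1}^{\gamma+1}+\mathbb E\|R_2\|_2^2=o(n),\qquad\lim_{n\to\infty}\frac{\mathbb E|\Sigma|}{n}>0. \tag{5.7}
$$

Since $\mathsf A=1_\Sigma\mathrm{Id}+R_1+R_2$, equation (2.5) gives, on $\mathbb R\times\mathbb T_\ell$,
$$
\nabla1_\Sigma=\mu+\mathcal N-\operatorname{div}(R_1+R_2).
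$$
The vector measure μ collects the dissipation, the Itô corrections, and the traces at times $0$ and $\zeta'$. Its total variation satisfies $\mathbb E\|\mu\|\lesssim1$. By Lemma 2.2, $\mathbb E\|\mathcal N\|_{H^{-1}}^2\lesssim1$.

Let $G=(1-K^2\Delta)^{-1}$, where $K\ge1$ is fixed and $\ell\ge K$. Then
$$
1_\Sigma=G1_\Sigma-K^2G\operatorname{div}(\mu+\mathcal N)+K^2G\operatorname{div}\operatorname{div}(R_1+R_2). \tag{5.8}
$$
We estimate the terms on the right, uniformly in $\ell$.

- Each time slice of Σ has length at most $2/\rho_*$, because the mass is 1. The symbol of $G$ is at most $(1+K^2\xi^2)^{-1}$, where ξ is the spatial frequency. By Plancherel,
$$
\|G1_\Sigma\|_2^2\lesssim K^{-1}\int\|1_\Sigma(t')\|_{L^1}^2\,dt'\lesssim|\Sigma|/K .
$$
- The operator $K^2G\operatorname{div}$ has an integrable kernel. It maps measures to $L^1$ and $H^{-1}$ to $L^2$, with norms depending only on $K$.
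- The operator $K^2G\operatorname{div}\operatorname{div}$ is bounded on $L^2$ and on $L^{\gamma+1}$, by Mikhlin's theorem and transference to the cylinder.

Chebyshev's inequality applied to (5.8) now gives
$$
|\Sigma|\le\frac CK|\Sigma|+C_K\big(\|\mu\|+\|\mathcal N\|_{H^{-1}}^2+\|R_1\|_{\gamma+1}^{\gamma+1}+\|R_2\|_2^2\big).
$$
Fix $K\ge2C$ and take expectations. We get $\mathbb E|\Sigma|=o(n)$, contradicting (5.7).

### 5.3 The acoustic case $E\to0$

Write $F^\circ=F-F(U_\circ)$, and put
$$
Q=\langle\mathsf d^4\rangle,\qquad\mathcal R=\mathsf d^3+(\rho M^2+\rho^{\gamma+1})1_{M\ge2K_0}.
$$
By (2.3), (3.4) and (5.1), $E\lesssim\langle e\rangle\lesssim Q^{1/2}+E^{3/2}$. With Lemma 3.2 this gives
$$
E^2\lesssim Q\lesssim E,\qquad\langle\mathcal R\rangle\lesssim Q^{3/4},\qquad E\langle\mathcal R\rangle=o(Q). \tag{5.9}
$$

Let $g,h\in C_c^\infty$. Subtracting the linear Taylor terms in $(\rho-1,m)$, which have mean zero, shows that
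$$
|\overline{\eta_g^\circ}|+|\overline{q_g^\circ}|\lesssim E\qquad\text{before }\zeta. \tag{5.10}
$$
By (2.3), we may take $N_g\lesssim\sqrt E$ and $L_g\lesssim1$. If $\nabla\eta_h(U_\circ)=0$, we may take $N_h\lesssim E$. In that case we may also take $L_h\lesssim\sqrt E$, because $\eta_{h'}/\rho=\partial_m\eta_h$ is bounded and vanishes at $U_\circ$. Thus, whenever $\nabla\eta_h(U_\circ)=0$, (3.1) gives
$$
\langle\eta_g^\circ q_h^\circ-\eta_h^\circ q_g^\circ\rangle=\big\langle\overline{\eta_g^\circ}\ \overline{q_h^\circ}-\overline{\eta_h^\circ}\ \overline{q_g^\circ}\big\rangle+O(E^2/n). \tag{5.11}
$$
The error is $o(Q)$.

**Step 1: only states near rest or near vacuum matter.** We claim that, for each $\delta>0$,
$$
\big\langle(1+\rho^{\gamma+1})1_{\mathsf d\ge\delta,\ \rho\ge\delta}\big\rangle=o(Q). \tag{5.12}
$$
Let ν be a vague limit of $Q^{-1}\langle\cdot\rangle$ on $\{\rho>0\}\setminus\{U_\circ\}$. By (3.3) and (5.9), $\int\mathsf d^4(1+\rho^{\gamma+1})\,d\nu<\infty$, and it suffices to prove that $\nu=0$.

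Let $\mathcal G_0$ be the space of $g\in C_c^\infty$ for which $\eta_g$ and $q_g$ are $O(\mathsf d^3)$ near $U_\circ$. It has finite codimension. For $g,h\in\mathcal G_0$, (5.9)–(5.11) give $\langle B_{g,h}\rangle=o(Q)$.

We have $|B_{g,h}|\lesssim\mathsf d^6$ near $U_\circ$, and $|B_{g,h}|\lesssim\rho^{\gamma+1}$ everywhere. Together with (3.3), this shows that nothing is lost in the limit at $U_\circ$, at the vacuum or at infinity. Therefore
$$
\int B_{g,h}\,d\nu=0\qquad(g,h\in\mathcal G_0). \tag{5.13}
$$
By bilinearity this also holds for complex-valued $g,h$.

Fix a real $\phi\in C_c^\infty(\mathbb R\setminus\{\pm1\})$ and put $g_\xi=\phi(v)e^{i\xi v}$. Choose a small neighbourhood $\mathcal O$ of $U_\circ$ on which $u\pm c$ stay away from $\operatorname{supp}\phi$. Integration by parts in $s$ shows that $\eta_{g_\xi}$ and $q_{g_\xi}$ are $O(|\xi|^{-\infty})$ in $C^3(\mathcal O)$. Here $O(|\xi|^{-\infty})$ means decay faster than every power.

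The space $\mathcal G_0$ is defined by the vanishing of finitely many Taylor coefficients at $U_\circ$. We can therefore move $g_\xi$ into $\mathcal G_0$ by subtracting a combination of finitely many fixed test functions, with coefficients $O(|\xi|^{-\infty})$. Apply (5.13) to the corrected $g_{-\xi}$ and $g_\xi$.

On $\mathcal O$, the integrand is $O(|\xi|^{-\infty})\,\mathsf d^6$. Off $\mathcal O$, the corrections contribute $O(|\xi|^{-\infty})\,\rho^2c$, by (2.1). Formula (2.1) also gives
$$
B_{g_{-\xi},g_\xi}=-i\theta\,\partial_\xi|\eta_{g_\xi}|^2 .
$$
Consequently $\Phi(\xi)=\int_{\mathcal O^c}|\eta_{g_\xi}|^2d\nu$ satisfies $\Phi'=O(|\xi|^{-\infty})$. By the Riemann–Lebesgue lemma and dominated convergence, $\Phi\to0$ at infinity. Hence $\Phi=O(|\xi|^{-\infty})$.

By Fubini and Plancherel, $\phi\,\pi_U$ has a smooth density for ν-almost every $U\notin\mathcal O$. But the density of $\pi_U$ is not smooth at either endpoint $u\pm c$. So $\phi(u\pm c)=0$ for ν-almost every $U$; on $\mathcal O$ this holds by construction.

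Varying φ in a countable family, we find that $u\pm c\in\{-1,1\}$ almost everywhere. Since $c>0$, this forces $U=U_\circ$. Thus $\nu=0$, and (5.12) follows.

**Step 2: entropy pairs adapted to sound waves.** Put
$$
W=u+c-1,\qquad Z=u-c+1,\qquad\alpha=\tfrac{1+\theta}2,\qquad\alpha'=\tfrac{1-\theta}2 .
$$
The next lemma imitates the classical Burgers pairs $(w,w^2/2)$ and $(w^2,2w^3/3)$.

**Lemma 5.1.** There are $g,h\in C_c^\infty$ such that $(\eta_g,q_g)(U_\circ)=(1,0)$, $(\eta_h,q_h)(U_\circ)=(0,1)$, and, near $U_\circ$,
$$
\eta_h^\circ=W^2+O(\mathsf d^3),\qquad q_h^\circ-\theta\eta_h^\circ=O(\mathsf d^3),\qquad q_g^\circ-\theta\eta_g^\circ=\tfrac\alpha2W^2+\alpha'WZ+O(\mathsf d^3),
$$
$$
B_+:=\eta_g^\circ q_h^\circ-\eta_h^\circ q_g^\circ=\tfrac\alpha6W^4+O(\mathsf d^5).
$$

*Proof.* Entropy pairs solve
$$
q_W=(\theta+\alpha W+\alpha'Z)\,\eta_W,\qquad q_Z=(-\theta+\alpha'W+\alpha Z)\,\eta_Z. \tag{5.14}
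$$
For $k=1,2$, seek formal solutions $\eta=\sum_{i\ge k}y_i(Z)W^i$ and $q=\sum_{i\ge k}z_i(Z)W^i$. The equations become
$$
z_i=(\theta+\alpha'Z)y_i+\alpha\tfrac{i-1}{i}y_{i-1},\qquad z_i'=(-\theta+\alpha Z)y_i'+\alpha'y_{i-1}' .
$$
Eliminating $z_i$ gives a linear ordinary differential equation for $y_i$ with leading coefficient $\theta(2-Z)$. We can solve these equations successively, with $y_k(0)=1$. Then
$$
\eta=W^k+O(\mathsf d^{k+1}),\qquad q-(\theta+\alpha'Z)\eta=\tfrac{\alpha k}{k+1}W^{k+1}+O(\mathsf d^{k+2}).
$$
These two formal pairs have the stated expansions, and we may add constants to them. It remains to realise their Taylor polynomials of degree 3 by weak entropy pairs.

The line $c=1$ is noncharacteristic for (5.14). The Taylor polynomials are therefore determined by $\partial_u^i\eta$ and $\partial_u^i(q-u\eta)$ at $U_\circ$, for $0\le i\le3$. For $(\eta_g,q_g)$, these eight numbers are
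$$
\int g^{(i)}d\varpi\qquad\text{and}\qquad\theta\int s\,g^{(i)}d\varpi .
$$

These functionals of $g$ are linearly independent. Indeed, a linear relation would give $p_1\hat\varpi+p_2\hat\varpi'=0$ for polynomials $p_1,p_2$. The function $\hat\varpi(\xi)$ is a multiple of $\xi^{-\lambda-1/2}J_{\lambda+1/2}(\xi)$, and the Bessel function has infinitely many simple zeros. So $p_2=0$, and then $p_1=0$. The eight numbers can thus be prescribed freely. ∎

**Step 3: the contradiction.** Take $g,h$ from the lemma, and put
$$
F=q_g^\circ-\theta\eta_g^\circ-\tfrac\alpha2\eta_h^\circ .
$$
Then (5.11) reads
$$
\langle B_+\rangle+\tfrac\alpha2\big\langle(\overline{\eta_h^\circ})^2\big\rangle=\big\langle\overline{\eta_g^\circ}\ \overline{(q_h^\circ-\theta\eta_h^\circ)}\big\rangle-\big\langle\overline{\eta_h^\circ}\,\bar F\big\rangle+o(Q). \tag{5.15}
$$
The first term on the right is $O(E\langle\mathcal R\rangle)=o(Q)$.

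For the second term, (5.2) shows that $\overline{\eta_h^\circ}$ differs from a deterministic constant $b=O(E)$ by $o(E)$, in expected supremum norm. Since $|\bar F|\lesssim E$,
$$
\big\langle\overline{\eta_h^\circ}\,\bar F\big\rangle=b\langle F\rangle+o(E^2).
$$
Put $H=(\rho-1)(p-\kappa)-\rho u^2$. Near $U_\circ$ we have $H=-WZ+O(\mathsf d^3)$, so $F=-\alpha'H+O(\mathcal R)$ everywhere. Since $\bar\rho=1$, (3.2) gives
$$
\langle H\rangle=\langle\rho p-p-\rho u^2\rangle=O(E/n).
$$
Thus $b\langle F\rangle=o(Q)$, and (5.15) yields $\langle B_+\rangle\le o(Q)$.

The reflection $(x,u)\mapsto(-x,-u)$ gives the same bound for $B_-(\rho,u):=B_+(\rho,-u)$, which equals $\frac\alpha6Z^4+O(\mathsf d^5)$ near $U_\circ$.

Near $U_\circ$ we therefore have $B_++B_-\gtrsim\mathsf d^4$. As $\rho\to0$, we have $B_\pm\to1$ uniformly in $u$, by (2.2) and the values prescribed at $U_\circ$. On the remaining states, $|B_\pm|+\mathsf d^4\lesssim1+\rho^{\gamma+1}$, and their contribution is $o(Q)$ by (5.12). Hence
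$$
Q\lesssim\langle B_++B_-\rangle+o(Q)\le o(Q).
$$
This is impossible, since $Q\gtrsim E^2>0$.

All three cases are excluded, and Proposition 4.1 is proved. ∎

## 6. Proof of Theorem 3

Let $a_j(x)$ be the coefficients in (1.3). Translating them by an adapted process $X(t)$ amounts to rotating each pair $(d\beta_k^\flat,d\beta_k^\sharp)$. By Lévy's theorem, the rotated processes are again independent Brownian motions.

By Lemma 2.1, the centred version of a solution is therefore an entropy solution with the autonomous coefficients
$$
a_j(x)-\overline{\rho a_j}. \tag{6.1}
$$
Conversely, every centred solution with coefficients (6.1) is the centred version of a solution with noise (1.3). To see this, apply Lemma 2.1 with $b_j=-\overline{\rho a_j}$ and rotate again.

### Existence

We use the Krylov–Bogoliubov argument on trajectories, as in [BFH].

The main theorem of [BV] gives martingale entropy solutions on any finite interval for bounded initial density and velocity and continuous coefficients with $|a|^2\lesssim1+M^2$. Take such a solution on $(0,2n)$, starting from rest. Centre it, and shift time by an independent random variable that is uniform on $(1,n)$. This gives a solution $V^n$ on $(0,n)$ with coefficients (6.1). Extend it by $U_\circ$ for later times.

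Since $I\le A^2/2$, Theorem 2 and (2.8) give, for $n>T\ge1$,
$$
\mathbb E\sup_{[0,T]}\mathcal E^n+\mathbb E\,\Gamma^n(0,T]\le C_T. \tag{6.2}
$$

*Tightness.* For large $E$, stop at time $T$ or when $\mathcal E^n$ first exceeds $4E$. This defines a window with $\tau=T$ and $\mathbb P(\zeta<T)\le C_T/E$. By (3.2), Lemma 3.2, (2.6) and Lemma 2.2, the following quantities on $(0,T)\times\mathbb T$ are bounded in probability:

- the integral of $\rho^{\gamma+1}+\rho M^3$;
- for each $g\in\mathcal G_*$, the norm of $\partial_t\eta_g+\partial_xq_g$ in the sum of the space of finite measures and $H^{-s}$, for a fixed $s<1$.

Any deterministic sequence for which these quantities are bounded is precompact in $L^1$. Indeed, by (2.2), $\eta_g$ and $q_g$ are bounded in $L^r$ for some $r>2$. Murat's lemma then makes $\partial_t\eta_g+\partial_xq_g$ precompact in $H^{-1}_{\rm loc}$. The div–curl lemma gives (2.4) for the Young measure at almost every point. The reduction theorem and the moment bounds give strong convergence of $(\rho,m)$ along a subsequence.

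Choose the bounds for the countably many $g$ and integer $T$ so that the exceptional probabilities have a small sum. This shows that the laws of $V^n$ are tight in $L^1_{\rm loc}([0,\infty)\times\mathbb T)$.

*Passage to the limit.* By Skorokhod's theorem, we may assume that $(V^n,\beta^n)\to(V,\beta)$ almost surely along a subsequence. The future increments of β are independent of the past of $(V,\beta)$. So the $\beta_j$ are Brownian motions for the usual augmentation of the joint filtration. Backward time averages give a progressively measurable version of $V$.

The bound on $\rho M^3$ implies that $\eta_g(V^n)$ and $q_g(V^n)$ converge in $L^1_{\rm loc}$, in probability, for every $g\in\mathcal G$. After testing (1.2), the stochastic integrands are bounded by $C\|a_j\|_\infty$ and converge in probability in $L^2(0,T;\ell^2)$. Together with the convergence of the Brownian motions, this implies convergence in probability of the stochastic integrals [DGT, Lemma 2.1].

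Thus (1.2) passes to the limit, and the energy bound follows from (6.2) and Fatou's lemma. So $V$ is a centred entropy solution with coefficients (6.1).

On a fixed time interval, the laws of $V^n$ and $V^n(\cdot+t)$ differ in total variation by $O(t/n)$. Hence $V$ is stationary. This proves part 1.

### The dissipation rate

Stationarity and (2.7) give
$$
\varepsilon=\mathbb EI=\tfrac12\sum_k\sigma_k^2\,\mathbb E\big(1-|\hat\rho_k|^2\big). \tag{6.3}
$$
This is positive because $\rho\in L^1$. Dividing the inequality of Theorem 1 by $t$ and letting $t\to\infty$ gives $\mathbb E\,\mathcal E^{3/2}\le C_\gamma\varepsilon$. This proves part 2.

Suppose that $A\le A_1$. By part 2, $\|\rho\|_\gamma\le C(\gamma,A_1)$ with probability at least $\frac12$. For any $k\ge1$ and any phase $x_0$, the set where $1-\cos(2\pi kx-x_0)<\delta$ has measure $O(\sqrt\delta)$. On the event just described, Hölder's inequality shows that this set carries at most half the mass, for some $\delta=\delta(\gamma,A_1)>0$. Hence $1-|\hat\rho_k|\ge\delta/2$ for all $k\ge1$ on that event, and (6.3) gives $\varepsilon\ge c_1A^2$.

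Now use (4.1) with the coefficients (6.1). Let $z_1,z_2$ be the Fourier coefficients in that sum that come from the cosine and sine of frequency $k$. Then $z_1+iz_2=\sigma_k(1-|\hat\rho_k|^2)$. Since $\mathbb EY_k$ is constant in time,
$$
\tfrac12\sigma_k^2\,\mathbb E\big(1-|\hat\rho_k|^2\big)^2\lesssim k\,\mathbb E\,\mathcal E^{3/2}.
$$
This proves part 3.

### Necessity of the moving frame

Suppose that a solution with noise (1.3) is itself stationary. Its momentum $P$ is then a stationary square-integrable martingale. Hence its quadratic variation $\int\sum_k\sigma_k^2|\hat\rho_k|^2dt$ vanishes.

Choose $k$ with $\sigma_k\ne0$. Then $\hat\rho_k\equiv0$, and the mass equation gives $\hat m_k\equiv0$. But the coefficients $z_1,z_2$ of $d\beta_k^\flat,d\beta_k^\sharp$ in $d\hat m_k$ satisfy $z_1+iz_2=\sigma_k\bar\rho\ne0$. So $\hat m_k$ has nonzero quadratic variation, a contradiction. This proves part 4. ∎
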